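\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On absolutely normal and continued fraction normal numbers\\ with nearly optimal joint discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct, in polynomial time, a real number whose continued fraction expansion and whose expansions in all integer bases have discrepancy $O((\log N)^{12.5}/N)$. The expansions are also independent of one another at nearly the optimal rate: any $d$ of them have joint discrepancy $O((\log N)^{3d/2+11}/N)$. By a theorem of Roth, only the exponent of the logarithm can be improved. The numbers with such bounds form a set of full Hausdorff dimension. The construction chooses the partial quotients so as to correct the accumulated errors in all the expansions at once.
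\end{abstract}

\bigskip

The digits of an irrational $x\in(0,1)$ in an integer base $b\geq2$ are generated by the map $T_b(x)=bx\bmod 1$, which preserves Lebesgue measure $\mu_b$. Its continued fraction digits, or partial quotients, are generated by the Gauss map $T_{\cf}(x)=1/x\bmod1$, with $T_\cf(0)=0$. This map preserves the measure $d\mu_{\cf}=dx/((1+x)\log2)$. We refer to the symbols $\cf,2,3,\dots$ as \emph{expansions}.

Let $\Gamma$ be a finite non-empty set of expansions. Write $T_\Gamma^nx=(T_\gamma^nx)_{\gamma\in\Gamma}$, and let $\mu_\Gamma$ be the product of the measures $\mu_\gamma$. For a set $A$ of positive integers define
\[
\Delta_N^{\Gamma,A}(x)=\sup_B\Big|\sum_{n\in A,\ n\leq N}\big(\one_B(T_\Gamma^nx)-\mu_\Gamma(B)\big)\Big|,
\qquad
D_N^\Gamma(x)=\frac1N\,\Delta_N^{\Gamma,\N}(x),
\]
where $B$ ranges over the boxes in $[0,1)^\Gamma$, that is, the products of half-open intervals. The number $x$ is absolutely normal if $D_N^{\{b\}}(x)\to0$ for every base $b$, and continued fraction normal if $D_N^{\{\cf\}}(x)\to0$. It is \emph{jointly normal} for $\Gamma$ if $D_N^\Gamma(x)\to0$. This stronger property adds that blocks of digits starting at the same place in the different expansions are asymptotically independent. The discrepancy $D_N^\Gamma(x)$ measures the speed of convergence, uniformly over blocks of all lengths.

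\begin{Theorem}\label{thm:main}
There is an algorithm that computes a number $x$ such that, for every $d\geq1$ and every set $\Gamma$ of $d$ expansions,
\[
D_N^\Gamma(x)=O_\Gamma\left(\frac{(\log N)^{3d/2+11}}{N}\right).
\]
It outputs the first $n$ partial quotients of $x$ after a number of bit operations polynomial in $n$.
\end{Theorem}

Roth~\cite{Roth} proved that every sequence in $[0,1)^d$ has discrepancy at least $c_d(\log N)^{d/2}/N$ for infinitely many $N$. This applies to $D_N^\Gamma$, because the increasing map $y\mapsto\log_2(1+y)$ sends $\mu_\cf$ to Lebesgue measure. So Theorem~\ref{thm:main} is optimal except for the exponent of the logarithm, and that exponent has to grow linearly with $d$.

If we do not ask for polynomial time, we come within a fixed power of the logarithm of the order $(\log N)^d/N$ of the classical low-discrepancy sequences. We can also prescribe subsequences, such as the primes, the squares and all arithmetic progressions.

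\begin{Theorem}\label{thm:dim}
Let $A_1,A_2,\dots$ be sets of positive integers. The numbers $x$ that satisfy
\[
\Delta_N^{\Gamma,A_l}(x)=O_{\Gamma,l}\big((\log N)^{d+12}\big)
\]
for every $l$, every $d$ and every set $\Gamma$ of $d$ expansions form a set of Hausdorff dimension $1$.
\end{Theorem}

{\bf On the problem of the speed of convergence to normality.}
Queff\'elec~\cite{Queffelec} and Bugeaud~\cite[Chapter~10]{Bugeaud} asked for a number that is normal both in integer bases and for continued fractions. Scheerer~\cite{Scheerer} gave a computable one. Becher and Yuhjtman~\cite{BY}, whose paper is our starting point, computed one with polynomially many operations, and Becher and Madritsch~\cite{BM} extended their method to treat the reciprocal as well. These constructions select blocks of digits that behave like typical ones.

Typical behaviour is far from optimal: for almost all $x$, the discrepancy in base $b$ is infinitely often of order $\sqrt{(\log\log N)/N}$, see~\cite{Philipp}. For a single base, Levin~\cite{Levin99} obtained $O((\log N)^2/N)$ by an algebraic construction. For all integer bases together he had obtained $O((\log N)^3/\sqrt N)$ in~\cite{Levin79}. The best published bound that we know is $O(N^{-1/2})$, due to Aistleitner, Becher, Scheerer and Slaman~\cite{ABSS}. Their algorithm takes exponential time, and they describe the order $N^{-1/2}$ as a barrier for probabilistic constructions. Becher, Scheerer and Slaman~\cite{BSS} asked whether an absolutely normal number with nearly optimal discrepancy can be computed in polynomial time. None of these discrepancy bounds covers the continued fraction, and none concerns joint distribution.

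Bergelson and Son~\cite{BS} proved that almost every number is jointly normal for every $\Gamma$. They asked for concrete examples, even for $\Gamma=\{\cf,b\}$. Theorem~\ref{thm:main} gives one number, computable in polynomial time, that is jointly normal for all $\Gamma$ at nearly the optimal rate. In particular it answers the question in~\cite{BSS}. We do not determine the best exponent of the logarithm, which for a single base is Korobov's problem (see~\cite{ABSS}). The constants in our algorithm are too large for practical use.
\medskip

{\bf About the proof of Theorem~\ref{thm:main}.}
Distinct expansions read $x$ at distinct speeds, a fact that also underlies~\cite{BS}. By the time we choose the $n$th digit of the fastest expansion in $\Gamma$, the $n$th digits of the others are already fixed. So the joint problem becomes a one-dimensional problem with weights that are known in advance.

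To solve that problem we choose the partial quotients according to a density close to~$1$. The density contains a linear correction that pushes the future digits against the error accumulated so far. This idea comes from the self-balancing walk of Alweiss, Liu and Sawhney~\cite{ALS}, which assigns signs to a fixed list of vectors. Here the vectors depend on the earlier choices, and each choice affects all the expansions. We therefore need the average effect of a correction to be independent of the past, and to vanish in the other expansions, up to errors smaller than every power of $1/N$.

Within one expansion we arrange this with Gordin's martingale decomposition~\cite{Gordin}. Between two integer bases it follows from a lower bound for linear forms in logarithms. Between the continued fraction and an integer base it follows from a mixing estimate for the Gauss map that holds uniformly against all exponentials. We prove that estimate by a mean square argument in the style of Kaufman~\cite{Kaufman}. Finally, we control the fluctuations with exponential supermartingales, as in Freedman's inequality~\cite{Freedman}, and we make the choices deterministic by the method of pessimistic estimators~\cite{Raghavan}.
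\medskip

{\bf Organisation of the paper.}
Section~\ref{sec:tools} contains the correlation estimates, Lemmas~\ref{lem:mix} and~\ref{lem:bases}. Section~\ref{sec:proof} begins with the main lemma, Lemma~\ref{lem:main}, which treats weighted sums. It continues with the algorithm, its correctness and its complexity, and ends with the Hausdorff dimension.

\section{Definitions and auxiliary lemmas}\label{sec:tools}

{\bf Notation.} We put $e(y)=e^{2\pi\mathrm iy}$, and we abbreviate $T_\cf$ and $\mu_\cf$ to $T$ and $\mu$. For an interval $I$, $|I|$ is its length and $E_Ig=|I|^{-1}\int_Ig(x)\,dx$. Vectors carry the Euclidean norm, and $\Lip g$ is the Lipschitz constant of $g$ on $[0,1]$. The letters $C$ and $c$ denote positive absolute constants that may change from line to line. Pointwise statements about $x\in I$ refer to irrational $x$.

\subsection{cf-ary intervals}

As in~\cite{BY}, a \emph{cf-ary interval} $I$ of order $\ord I=r$ is the interval of numbers with $r$ prescribed initial partial quotients. Let $p'/q'$ and $p/q$ be the last two convergents that these determine, and put $\beta_I=q'/q\in[0,1]$ and $Q_I(y)=q+q'y$. The inverse of $T^r$ on $I$ is $\psi_I(y)=(p+p'y)/Q_I(y)$, and
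\[
\psi_I'=(-1)^rQ_I^{-2},\qquad |I|=\frac1{q(q+q')},\qquad \frac{|I|}2\leq|\psi_I'|\leq2|I|.
\]
The \emph{child} $J$ of $I$ obtained by appending the digit $a$ satisfies
\begin{equation}\label{eq:child}
\frac1{6a^2}\leq\frac{|J|}{|I|}=\frac{1+\beta_I}{(a+\beta_I)(a+1+\beta_I)}\leq\min\Big(\frac12,\frac2{a^2}\Big).
\end{equation}
Hence there is a constant $C_0\geq2$ such that, summing over the cf-ary $J\subset I$ of order $r+k$,
\begin{equation}\label{eq:moment}
\sum_J\big(|J|/|I|\big)^{3/4}\leq C_0^k.
\end{equation}

\begin{Lemma}\label{lem:sep}
If $J$ and $J'$ are distinct cf-ary subintervals of $I$ of the same order, then $|\beta_J-\beta_{J'}|\geq\min(|J|,|J'|)/(8|I|)$.
\end{Lemma}

\begin{proof}
Suppose that $J$ appends the digits $a_1,\dots,a_k$ to $I$, and let $J^*$ be the cf-ary interval with digits $a_k,\dots,a_1$. The recursion for the denominators gives $\beta_J=\psi_{J^*}(\beta_I)$. Reversing a finite continued fraction does not change its denominator, so $|J^*|\geq|T^rJ|/2\geq|J|/(4|I|)$.

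The intervals $J^*$ and $J'^*$ are disjoint, and the maps $\psi_{J^*}$ and $\psi_{J'^*}$ have the same orientation. So the segment between $\beta_J$ and $\beta_{J'}$ contains the image of $[0,\beta_I]$ under one of these maps and the image of $[\beta_I,1]$ under the other. Its length is thus at least $\min(|J^*|,|J'^*|)/2$.
\end{proof}

\subsection{Transfer operators}

For a bounded function $g$ on $[0,1]$ let
\[
\cL_bg(y)=\frac1b\sum_{a=0}^{b-1}g\Big(\frac{a+y}b\Big),\qquad
\cL_\cf g(y)=\sum_{a\geq1}\frac{1+y}{(a+y)(a+1+y)}\,g\Big(\frac1{a+y}\Big).
\]
For each expansion $\gamma$ the operator $\cL_\gamma$ does not increase the supremum norm, and
\[
\int g\cdot(g'\circ T_\gamma)\,d\mu_\gamma=\int(\cL_\gamma g)\,g'\,d\mu_\gamma,\qquad \cL_\gamma(g\circ T_\gamma)=g\ \text{ on }[0,1),
\]
for all bounded measurable $g$ and $g'$. The next lemma is immediate for integer bases. For the Gauss map it is the Gauss--Kuzmin--L\'evy theorem for Lipschitz functions, see~\cite[Chapter~2]{IK}. It extends to vector-valued functions by taking inner products with unit vectors.

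\begin{Lemma}\label{lem:GKL}
For every expansion $\gamma$, every Lipschitz function $g$ and every $k\geq0$,
\[
\Big\|\cL_\gamma^kg-\int g\,d\mu_\gamma\Big\|_\infty\leq\Lip(\cL_\gamma^kg)\leq Ce^{-ck}\Lip g.
\]
\end{Lemma}

\subsection{Correlation between the continued fraction and an integer base}

In this subsection $I$ is a cf-ary interval of order $r$, $\xi$ is a real number and $\Xi=|\xi||I|$. Note that $|E_Ie(\xi x)|\leq1/\Xi$.

\begin{Lemma}\label{lem:osc}
If $\Xi\geq1$, $k\geq0$ and $g$ is measurable with $|g|\leq1$, then
\[
\big|E_I[g(T^{r+k}x)e(\xi x)]\big|\leq C\big(2^{-k/2}+C_0^k\,\Xi^{-1/16}\big).
\]
\end{Lemma}

\begin{proof}
Split $I$ into the cf-ary intervals $J$ of order $r+k$. By~\eqref{eq:moment}, those with $|J|<\Xi^{-1/4}|I|$ have total length at most $C_0^k\Xi^{-1/16}|I|$. The integral over the remaining ones equals $\int_0^1gW\,dy$, where
\[
W=\sum_{|J|\geq\Xi^{-1/4}|I|}Q_J^{-2}\,e(\xi\psi_J).
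\]
It suffices to show that $\int_0^1|W|^2\,dy\leq C(2^{-k}+\Xi^{-1/4})|I|^2$. Expand the square. The diagonal contributes at most $4\sum|J|^2\leq4\cdot2^{-k}|I|^2$.

Now let $J\neq J'$. By Lemma~\ref{lem:sep},
\[
\Big|\frac{d}{dy}\log\frac{Q_J}{Q_{J'}}\Big|=\frac{|\beta_J-\beta_{J'}|}{(1+\beta_Jy)(1+\beta_{J'}y)}\geq\frac{\Xi^{-1/4}}{32}.
\]
So the set where $|\log(Q_J/Q_{J'})|<\Xi^{-1/2}$ is an interval of length at most $64\,\Xi^{-1/4}$, and it contributes $O(\Xi^{-1/4}|J||J'|)$. Outside this interval,
\[
|Q_J^2-Q_{J'}^2|\geq2\,\Xi^{-1/2}Q_JQ_{J'}\geq(\Xi|J||J'|)^{-1/2},
\]
and the integrand is
\[
\frac{e(\xi(\psi_J-\psi_{J'}))}{Q_J^2Q_{J'}^2}=\frac{\pm1}{2\pi\mathrm i\,\xi\,(Q_J^2-Q_{J'}^2)}\,\frac d{dy}e(\xi(\psi_J-\psi_{J'})).
\]
Since $Q_J^2-Q_{J'}^2$ has degree at most $2$, this region splits into at most three intervals on which $1/(Q_J^2-Q_{J'}^2)$ is monotone. Integration by parts bounds its contribution by
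\[
C\,\Xi^{-1/2}|I|\sqrt{|J||J'|}\leq C\,\Xi^{-1/4}|J||J'|.
\]
Summing over $J$ and $J'$ completes the proof.
\end{proof}

\begin{Lemma}\label{lem:mix}
\begin{enumerate}
\item For every real $\xi$, every $k\geq0$ and every bounded measurable $g$,
\[
\Big|E_I[g(T^{r+k}x)e(\xi x)]-\int g\,d\mu\cdot E_Ie(\xi x)\Big|\leq Ce^{-ck}\|g\|_\infty.
\]
\item If $\Xi\geq1$ and $g$ is Lipschitz then, for every $n\geq0$,
\[
\big|E_I[g(T^nx)e(\xi x)]\big|\leq C\,\Xi^{-c}\big(\|g\|_\infty+\Lip g\big).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
{\em 1.} We may assume that $\int g\,d\mu=0$ and $|g|\leq1$. The substitution $x=\psi_I(y)$ turns the average into $\int g\cdot\cL_\cf^k\omega\,d\mu$, where
\[
\omega(y)=(\log2)\frac{(1+y)(1+\beta_I)}{(1+\beta_Iy)^2}\,e(\xi\psi_I(y)),\qquad\Lip\omega\leq C(1+\Xi).
\]
Lemma~\ref{lem:GKL} bounds it by $C(1+\Xi)e^{-c_0k}$ for a constant $c_0>0$. This suffices when $\Xi\leq e^{c_0k/2}$. Otherwise put $k'=\lfloor c_0k/(64\log C_0)\rfloor$, where we may assume $c_0\leq1$. Lemma~\ref{lem:osc}, applied to $k'$ and to the function $g\circ T^{k-k'}$, gives the bound $C(2^{-k'/2}+e^{-c_0k/64})$.

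{\em 2.} Put $k=\lfloor\log\Xi/(16\log C_0)\rfloor$. If $n\geq r+k$, apply part~1. If $n<r+k$, then $g\circ T^n$ varies by at most $2^{-k}\Lip g$ on each cf-ary $J\subset I$ of order $r+2k$. We replace it by a constant on each $J$ and use~\eqref{eq:moment}:
\[
\sum_J\Big|\int_Je(\xi x)\,dx\Big|\leq\sum_J|J|^{3/4}|\xi|^{-1/4}\leq C_0^{2k}\,\Xi^{-1/4}|I|\leq\Xi^{-1/8}|I|.\qedhere
\]
\end{proof}

\subsection{Correlation between two integer bases}

We use the following case of the theorem of Baker and W\"ustholz~\cite{BW}. For $j=1,2,3$, let $\alpha_j$ be a positive rational with numerator and denominator at most $H_j\geq3$, and let $n_j$ be an integer of absolute value at most $R\geq3$. If $\Lambda=\sum_jn_j\log\alpha_j$ is not zero, then
\[
\log|\Lambda|\geq-C\log H_1\log H_2\log H_3\log R.
\]

\begin{Lemma}\label{lem:bases}
Let $t,R\geq3$, and let $b,b'\leq t$ be bases that are not perfect powers. Let $h,h'\in[-R,R]$ and $i,i'\in[0,R]$ be integers with $b\nmid h$, $b'\nmid h'$ and $i>2\log_2t\log_2R$. If $(b,i,h)\neq(b',i',h')$, then
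\[
|hb^i-h'b'^{\,i'}|\geq b^i\exp\big(-C(\log t)^2(\log R)^2\big).
\]
\end{Lemma}

\begin{proof}
The claim is trivial when $h$ and $h'$ have opposite signs, so we may take both positive. We first check that $hb^i\neq h'b'^{\,i'}$. If $b=b'$, this holds because $b$ divides neither $h$ nor $h'$. If $b\neq b'$, the two bases are multiplicatively independent. So there are two primes $p$ for which the vectors of valuations $(v_p(b),v_p(b'))$ are linearly independent. Equality would give $|iv_p(b)-i'v_p(b')|\leq\log_2R$ for both primes. Cramer's rule would then give $i\leq2\log_2t\log_2R$, contrary to the hypothesis.

Thus $\Lambda=i'\log b'-i\log b+\log(h'/h)\neq0$. The result follows from the bound above, since $|hb^i-h'b'^{\,i'}|=hb^i|1-e^\Lambda|\geq b^i\min(1,|\Lambda|)/2$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:dim}}\label{sec:proof}

One step of the construction appends $k$ digits to a cf-ary interval of order $r$. We always assume that $r\geq r_*$, a sufficiently large absolute constant, and we put
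\[
L=\lceil2\log_2r\rceil,\qquad t=\lfloor\tfrac12\log_2L\rfloor,\qquad w=tL^2,\qquad k=\lceil r/t\rceil.
\]
A quantity is \emph{negligible} if it is $O_\alpha(r^{-\alpha})$ for every $\alpha>0$. For example, $r^Ce^{-cw}$ is negligible. A cf-ary interval is \emph{moderate} if its order is at most $2r$ and its digits are at most $r^2$.

Let $\cS$ consist of $\cf$ and of the bases $b\leq t$ that are not perfect powers. The \emph{position} of an index $i\geq0$ relative to a cf-ary interval $I$ is
\[
\pos_I(\cf,i)=i-\ord I,\qquad\pos_I(b,i)=\log_2(b^i|I|).
\]
The positions of consecutive indices differ by at least $1$. By~\eqref{eq:child}, appending a digit at most $r^2$ to $I$ lowers every position by at least $1$ and at most $\log_2(6r^4)\leq w$. If $I$ is moderate, every index of position at most $2w$ is less than $r^2$.

\begin{Lemma}[main lemma]\label{lem:main}
There is an absolute constant $C_1$ with the following property. Let $I_0$ be a moderate interval of order $r$. For $\sigma\in\cS$, let $i_\sigma$ be the least $i$ with $\pos_{I_0}(\sigma,i)\geq w$. Let $D\leq r^3$. Let vectors $u_{\sigma,i}\in\R^D$ be given for $\sigma\in\cS$ and $i\leq r^2$, together with a set $V\subset\R^D$ of at most $r^{5t}$ vectors. Assume that all these vectors have non-negative entries and norm at most $1$.

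Call a moderate interval $J\subset I_0$ of order $r+k$ \emph{balanced} if
\begin{equation}\label{eq:balanced}
\Big|\sum_{i=i_\sigma}^n\ip v{u_{\sigma,i}}\big(\one_U(T_\sigma^ix)-\mu_\sigma(U)\big)\Big|\leq C_1t^9L^{11}
\end{equation}
for all $x\in J$, $\sigma\in\cS$ and $v\in V$, all intervals $U\subset[0,1)$, and all $n$ with $\pos_J(\sigma,n)\leq2w$. Then:
\begin{enumerate}
\item The balanced intervals have total length at least $\frac12e^{-k/w}|I_0|$.
\item If $\#V\leq r^3$ and the given vectors can be computed in time polynomial in $r$ and in the number of bits of precision, then a balanced interval can be found in time polynomial in $r$.
\end{enumerate}
\end{Lemma}

We prove part~1 in the next two subsections, and part~2 in Section~\ref{sec:complexity}.

\subsection{Almost orthogonal terms}

Fix $\sigma\in\cS$. Let $f:[0,1]\to\R^{2r^4}$ have as coordinates the functions $h^{-1/2}\cos2\pi hy$ and $h^{-1/2}\sin2\pi hy$ for $1\leq h\leq r^4$, each with its $\mu_\sigma$-mean subtracted. Then $\|f\|_\infty\leq C\sqrt L$ and $\Lip f\leq Cr^4$. Define functions with values in $\R^D\otimes\R^{2r^4}$ by $g_{i_\sigma-1}=0$ and
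\[
g_i=u_{\sigma,i}\otimes f+\cL_\sigma g_{i-1}=\sum_{n=0}^{i-i_\sigma}u_{\sigma,i-n}\otimes\cL_\sigma^nf\qquad(i_\sigma\leq i\leq r^2).
\]
By Lemma~\ref{lem:GKL}, both $g_i$ and $\cL_\sigma g_i$ have Lipschitz constant $O(r^4)$, and
\[
\|g_i\|_\infty\leq C\sum_{n\geq0}\min\big(\sqrt L,\,r^4e^{-cn}\big)\leq G/2,
\]
where $G$ is a suitable constant multiple of $L^{3/2}$. A \emph{term} is a pair $j=(\sigma,i)$ with $i_\sigma\leq i\leq r^2$. We associate to it
\[
\phi_j=\frac{g_i-(\cL_\sigma g_i)\circ T_\sigma}G,\qquad Z_j(x)=\phi_j(T_\sigma^ix),\qquad\Sigma_j=\int\phi_j\phi_j^\top\,d\mu_\sigma.
\]
Then $|Z_j|\leq1$, and $\Sigma_j$ is a symmetric matrix with eigenvalues in $[0,1]$. Also $\cL_\sigma\phi_j=0$, so $\phi_j$ has mean zero. If $\sigma$ is a base $b$, it follows that $\phi_j$ is a trigonometric polynomial whose frequencies $h$ satisfy $|h|\leq r^4$ and $b\nmid h$. The sum of the $Z_j$ telescopes:
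\begin{equation}\label{eq:telescope}
\sum_{i=i_\sigma}^nu_{\sigma,i}\otimes f(T_\sigma^ix)=G\sum_{i=i_\sigma}^nZ_{\sigma,i}(x)+(\cL_\sigma g_n)(T_\sigma^{n+1}x).
\end{equation}

\begin{Lemma}\label{lem:orth}
Let $I$ be a cf-ary interval and let $j=(\sigma,i)$ be a term.
\begin{enumerate}
\item If $\pos_I(j)\leq-w/3$, the oscillation of $Z_j$ on $I$ is negligible.
\item If $\pos_I(j)\geq w$, then $E_IZ_j$ and $E_I[Z_jZ_j^\top]-\Sigma_j$ are negligible. So is $E_I[Z_{j'}Z_j^\top]$ for every term $j'=(\sigma',i')$ such that $\sigma'\neq\sigma$ or $i'<i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For part~1, the points $T_\sigma^ix$ and $T_\sigma^{i+1}x$ vary on $I$ by at most $t2^{-w/3}$, modulo $1$ if $\sigma$ is a base. The functions $g_i$ and $\cL_\sigma g_i$ have Lipschitz constant $O(r^4)$, and they are periodic if $\sigma$ is a base.

For part~2, the dimension and the number of frequencies are polynomial in $r$. So we may argue for each matrix entry and each frequency separately.

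{\em Case $\sigma=\cf$.} The first two claims follow from Lemma~\ref{lem:mix}.1 with $\xi=0$. If $\sigma'$ is a base, apply the same lemma to each frequency $\xi$ of $Z_{j'}$. If $\sigma'=\cf$ and $\pos_I(j')\geq w/3$, that lemma shows that $E_I[Z_{j'}Z_j^\top]$ differs negligibly from
\[
\int\phi_{j'}\,(\phi_j\circ T^{i-i'})^\top d\mu=\int(\cL_\cf^{i-i'}\phi_{j'})\,\phi_j^\top\,d\mu=0.
\]
If $\sigma'=\cf$ and $\pos_I(j')<w/3$, split $I$ into the cf-ary intervals $J$ of order $\ord I+\lceil2w/3\rceil$. On each of them the oscillation of $Z_{j'}$ is negligible by part~1, and $E_JZ_j$ is negligible by Lemma~\ref{lem:mix}.1.

{\em Case $\sigma=b$.} Every frequency $\xi=hb^i$ of $Z_j$ has $|\xi||I|\geq2^w$. This settles $E_IZ_j$, and by Lemma~\ref{lem:mix}.2 it settles the case $\sigma'=\cf$. In the remaining cases we multiply two trigonometric polynomials. Since $i\geq w/\log_2t$, Lemma~\ref{lem:bases} applies with $R=r^4$. Apart from the constant term $\Sigma_j$ of $Z_jZ_j^\top$, every frequency $\xi$ in these products satisfies
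\[
|\xi||I|\geq2^w\exp\big(-C(\log t)^2L^2\big)\geq2^{w/2}.\qedhere
\]
\end{proof}

Next we fix the directions in which the sums of the $Z_{\sigma,i}$ have to be controlled. Consider an arc of $\R/\mathbb Z$ with endpoints in $r^{-2}\mathbb Z$, possibly empty or the whole circle. Let $\omega$ be the Fej\'er mean of degree $r^4$ of its indicator. The $h$th Fourier coefficient of $\omega$ is at most $1/|h|$ in absolute value. Hence, for an absolute constant $C_2$,
\begin{equation}\label{eq:fejer}
\omega-\int\omega\,d\mu_\sigma=\ip{\alpha_\omega}f\quad\text{with}\quad|\alpha_\omega|\leq C_2\sqrt L.
\end{equation}
Let $\cN_\sigma$ consist of the following vectors and their negatives:
\begin{itemize}
\item[-] $v\otimes\alpha_\omega/(C_2\sqrt L)$, for $v\in V$ and $\omega$ as above;
\item[-] $(g_i(y)-\cL_\sigma g_i(y'))/G$, for $i_\sigma\leq i\leq r^2$ and $y,y'\in[0,1]\cap r^{-7}\mathbb Z$.
\end{itemize}
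They all have norm at most $1$. Every value of every $Z_{\sigma,i}$ is within $r^{-2}$ of $\cN_\sigma$.

\subsection{Correcting the accumulated error}

A \emph{test} is a triple $(\sigma,n,\nu)$ with $\sigma\in\cS$, $i_\sigma-1\leq n\leq r^2$ and $\nu\in\cN_\sigma$. Let $m=O(tL)$ be a positive integer such that there are at most $e^m/4$ tests. Put
\[
\ell=4tw,\qquad\lambda=2^{-12}\ell^{-4},\qquad\kappa=16\lambda^2\ell,\qquad\eta=\frac{64\lambda^2\ell^2}m,\qquad K=\frac{2m}\lambda=O(t^9L^9).
\]

{\em States.} A state consists of the following data:
\begin{itemize}
\item[-] a cf-ary interval $I$;
\item[-] for each $\sigma\in\cS$, an index $n_\sigma$ and a vector $S_\sigma$;
\item[-] a set of \emph{active} terms $j$, each with a vector $\theta_j$ and an integer counter $\tau_j$.
\end{itemize}
A state determines a function $\rho$ on $I$ with $E_I\rho=1$, and vectors $M_\sigma$, by
\[
\rho=1+\sum_{j\text{ active}}\ip{\theta_j}{Z_j-E_IZ_j},\qquad
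M_\sigma=S_\sigma+\sum_{(\sigma,i)\text{ active}}E_I[\rho Z_{\sigma,i}].
\]
The function $\rho$ is the density used to choose the next digit. The vector $M_\sigma$ is the resulting forecast for $\sum_{i\leq n_\sigma}Z_{\sigma,i}$. Initially $I=I_0$, $n_\sigma=i_\sigma-1$, $S_\sigma=0$, and no term is active. There are three operations.
\begin{description}
\item[\textnormal{\em Admission of $j=(\sigma,n_\sigma+1)$.}] Put $\theta_j=-\eta M_\sigma$ and $\tau_j=\ell$. Then make $j$ active and increase $n_\sigma$ by $1$.
\item[\textnormal{\em Refinement to a child $J$ of $I$.}] Divide every $\theta_j$ by $p_J=E_J\rho$, decrease every $\tau_j$ by $1$, and replace $I$ by $J$. The new density is exactly the restriction of $\rho/p_J$ to $J$.
\item[\textnormal{\em Retirement of an active $j=(\sigma,i)$.}] Add $E_IZ_j$ to $S_\sigma$ and make $j$ inactive.
\end{description}
A \emph{run} begins by admitting, one at a time, all the terms of position at most $2w$. It then repeats the following $k$ times: refine, retire the active terms of position less than $-w$, and admit the new terms of position at most $2w$. The only freedom is in the choice of the children.

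As long as the chosen digits are at most $r^2$, each term has position in $[w,2w]$ when it is admitted. It stays active for at most $3w+1\leq\ell$ refinements, so $\tau_j\geq0$. At most $t(3w+1)\leq\ell$ terms are active at once. The active indices of $\sigma$ are consecutive and end at $n_\sigma$.
\smallskip

{\em The potential.} Fix a test $(\sigma,n,\nu)$, and omit $\sigma$ from the notation for its terms. Define, backwards from $\nu_n=\nu$,
\[
\nu_{i-1}=(1-\eta\Sigma_i)\nu_i,\qquad\varepsilon_i=\ip{\nu_i}{\Sigma_i\nu_i}\qquad(i_\sigma\leq i\leq n).
\]
These vectors do not depend on the run. As the eigenvalues of $\Sigma_i$ lie in $[0,1]$, we have $|\nu_{i-1}|^2\leq|\nu_i|^2-\eta\varepsilon_i$ and $|\nu_i-\nu_{i-1}|^2\leq\eta^2\varepsilon_i$. In particular $|\nu_i|\leq1$ and $\sum_i\varepsilon_i\leq1/\eta$. Put
\[
\zeta_i=2\ell\eta^2\sum_{i<i'\leq\min(n,i+\ell)}\varepsilon_{i'},\qquad
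F_i(x)=2\ip{\nu_i}{Z_i(x)}^2+\zeta_i,\qquad\overline F_i=2\varepsilon_i+\zeta_i.
\]
Using $\ell\eta\leq1$ and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:F}
0\leq F_i\leq4,\qquad\sum_i\overline F_i\leq\frac4\eta,\qquad\ip{\nu_{i'}}{Z_i}^2\leq F_i\quad\text{for }i\leq i'\leq\min(n,i+\ell).
\end{equation}
The test is \emph{open} in a state if $n_\sigma\leq n$. In that case let
\[
Y=\ip{\nu_{n_\sigma}}{M_\sigma},\qquad P=\sum_{(\sigma,i)\text{ active}}\tau_i\,E_IF_i+\ell\sum_{n_\sigma<i\leq n}\overline F_i\ \geq0.
\]
Thus $Y$ is the part of the error in direction $\nu$ that will survive the corrections up to index $n$, and $P$ accounts for the variance that is still to come. The \emph{potential} of the state is
\[
\Phi=\sum_{\text{open tests}}\exp(\lambda Y+\kappa P-2m).
\]
Initially $Y=0$ and $\kappa P\leq4\kappa\ell/\eta=m$, so $\Phi\leq1/4$. A run \emph{fails}, and stops, as soon as it chooses a digit greater than $r^2$ or reaches a state with $\Phi>1$.

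\begin{Lemma}\label{lem:invariant}
Until a run fails, every state satisfies $|\rho-1|\leq1/(4\ell)$ on $I$, $|\theta_j|\leq2r^2$ for all active $j$, and $|\ip\nu{M_\sigma}|\leq K$ for all $\sigma\in\cS$ and $\nu\in\cN_\sigma$.
\end{Lemma}

\begin{proof}
The last bound follows from $\Phi\leq1$, because the tests $(\sigma,n_\sigma,\pm\nu)$ are open and $P\geq0$.

We prove the other two by induction on the number of operations. While $\rho$ is positive we have $|M_\sigma|\leq r^2$, since $M_\sigma$ is a sum of at most $r^2$ vectors of norm at most $1$. Every value of $Z_j$ is within $r^{-2}$ of $\cN_\sigma$. So when $j$ is admitted, $|\theta_j|\leq r^2$ and, for all $x$,
\[
|\ip{\theta_j}{Z_j(x)}|\leq\eta(K+1)\leq2\eta K=256\lambda\ell^2=\frac1{16\ell^2}.
\]
By the induction hypothesis, the later refinements multiply $\theta_j$ by a total factor of at most $(1-1/(4\ell))^{-\ell}\leq4/3$. Hence $|\theta_j|\leq\frac43r^2$ and $|\ip{\theta_j}{Z_j}|\leq1/(12\ell^2)$ while $j$ is active. This gives $|\rho-1|\leq1/(6\ell)$, which is better than required.
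\end{proof}

For the children $J$ of $I$ define $\pi(J)=p_J|J|/|I|$. These numbers are positive and add up to~$1$. By~\eqref{eq:child} and Lemma~\ref{lem:invariant}, the children with digit greater than $r^2$ have total probability at most $3/r^2$.

\begin{Lemma}\label{lem:potential}
Consider a state of a run that has not failed.
\begin{enumerate}
\item An admission or a retirement multiplies $\Phi$ by at most $1$ plus a negligible quantity.
\item If the next operation is a refinement, and $\Phi_J$ is the potential after refining to $J$, then $\sum_J\pi(J)\Phi_J\leq\Phi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
{\em 1.} By Lemma~\ref{lem:orth}.1, a retirement changes $\rho$ and every $M_\sigma$ negligibly. It does not increase any $P$.

The admission of $j=(\sigma,i)$ replaces $\rho$ by $\rho^+=\rho+\ip{\theta_j}{Z_j-E_IZ_j}$. By Lemma~\ref{lem:orth}.2 we have, up to negligible errors,
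\[
E_I[\rho^+Z_j]=\Sigma_j\theta_j,\qquad E_I[\rho^+Z_{j'}]=E_I[\rho Z_{j'}]\quad\text{for every other active }j'.
\]
So, up to negligible errors, $M_\sigma$ becomes $(1-\eta\Sigma_j)M_\sigma$ and the other vectors $M_{\sigma'}$ do not change. The tests $(\sigma,i-1,\nu)$ are closed, which lowers $\Phi$. For any other open test of $\sigma$, the value of $Y$ changes negligibly, because
\[
\ip{\nu_i}{(1-\eta\Sigma_j)M_\sigma}=\ip{\nu_{i-1}}{M_\sigma}.
\]
In $P$ the summand $\ell\,\overline F_i$ is replaced by $\ell\,E_IF_i$. This is again a negligible change, by Lemma~\ref{lem:orth}.2.

{\em 2.} Fix an open test $(\sigma,n,\nu)$. The sums below run over the active indices of $\sigma$. Write $\mathbf E$ for the average over $J$ with weights $\pi(J)$, write $\delta Y$ and $\delta P$ for the increments of $Y$ and $P$, and put $Q=\sum_iE_IF_i$.

Let $X=\sum_i\ip{\nu_{n_\sigma}}{Z_i}$. Then $\delta Y=E_J[\rho X]/p_J-E_I[\rho X]$ is the difference between a conditional mean and the mean of $X$ under the density $\rho$. Therefore, by~\eqref{eq:F},
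\[
\mathbf E\,\delta Y=0,\qquad|\delta Y|\leq2\ell,\qquad\mathbf E(\delta Y)^2\leq E_I[\rho X^2]\leq2\ell Q.
\]
Next, $\delta P=\sum_i\big((\tau_i-1)E_JF_i-\tau_iE_IF_i\big)$, where $1\leq\tau_i\leq\ell$. Since $p_J\leq1+1/(4\ell)$, we have $\mathbf E\,E_JF_i\leq(1+1/(4\ell))E_IF_i$. It follows that
\[
\mathbf E\,\delta P\leq-\tfrac34Q,\qquad\mathbf E|\delta P|\leq2\ell Q,\qquad|\delta P|\leq4\ell^2,\qquad\mathbf E(\delta P)^2\leq8\ell^3Q.
\]
The increment $z=\lambda\,\delta Y+\kappa\,\delta P$ of the exponent satisfies $|z|\leq1$, so $e^z\leq1+z+z^2$. Hence
\[
\mathbf E\,e^z\leq1+\big(-\tfrac34\kappa+4\lambda^2\ell+16\kappa^2\ell^3\big)Q=1+\kappa\big(-\tfrac12+256\lambda^2\ell^4\big)Q\leq1.
\]
Summing over the open tests gives the claim.
\end{proof}

\begin{Lemma}\label{lem:success}
If $C_1$ is large enough, every run that does not fail ends in a balanced interval.
\end{Lemma}

\begin{proof}
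Let $J$ be the final interval, let $x\in J$, and let $n\geq i_\sigma$ satisfy $\pos_J(\sigma,n)\leq2w$. Some state of the run has $n_\sigma=n$, and its interval contains $x$. In that state, the contribution of a retired term $j$ to $M_\sigma$ differs negligibly from $Z_j(x)$. The contribution of an active term differs from $Z_j(x)$ by at most $2$. So, by Lemma~\ref{lem:invariant},
\[
\Big|\sum_{i=i_\sigma}^n\ip\nu{Z_{\sigma,i}(x)}\Big|\leq K+2\ell+1\qquad(\nu\in\cN_\sigma).
\]
Together with~\eqref{eq:telescope} and~\eqref{eq:fejer}, this gives, for every $v\in V$ and each of our Fej\'er means $\omega$,
\begin{equation}\label{eq:smooth}
\Big|\sum_{i=i_\sigma}^n\ip v{u_{\sigma,i}}\Big(\omega(T_\sigma^ix)-\int\omega\,d\mu_\sigma\Big)\Big|\leq C\sqrt L\,GK\leq Ct^9L^{11}.
\end{equation}

Given an interval $U$, move each endpoint outwards by between $r^{-2}$ and $2r^{-2}$ to a point of $r^{-2}\mathbb Z$. Let $\omega^+$ be the Fej\'er mean for the resulting arc. Define $\omega^-$ in the same way, moving the endpoints inwards. The Fej\'er kernel of degree $r^4$ is non-negative and has mass $O(r^{-2})$ outside $[-r^{-2},r^{-2}]$. Thus
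\[
\omega^--Cr^{-2}\leq\one_U\leq\omega^++Cr^{-2},\qquad\int\omega^\pm\,d\mu_\sigma=\mu_\sigma(U)+O(r^{-2}).
\]
The weights $\ip v{u_{\sigma,i}}$ lie in $[0,1]$ and there are at most $r^2$ of them. So~\eqref{eq:smooth} implies~\eqref{eq:balanced}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}, part 1]
At each refinement choose the child $J$ at random, with probability $\pi(J)$. A run has $O(tr^2)$ operations. So, by Lemma~\ref{lem:potential}, the expected value of $\Phi$ when the run ends or fails is at most $1/4$ plus a negligible quantity. The probability of choosing a digit greater than $r^2$ is at most $3k/r^2$. By Markov's inequality, the run fails with probability at most $1/2$.

By Lemma~\ref{lem:invariant}, the probability of ending without failure in a given interval $J$ is at most $(1+1/(4\ell))^k|J|/|I_0|\leq e^{k/w}|J|/|I_0|$. The claim now follows from Lemma~\ref{lem:success}.
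\end{proof}

\subsection{Algorithm}

Fix sets $A_1,A_2,\dots$ of positive integers. We may assume that $A_1=\N$, and for Theorem~\ref{thm:main} we take all of them equal to $\N$.

The \emph{speed} of an expansion is $\chi(b)=\log b$ or $\chi(\cf)=\pi^2/(6\log2)$. The speeds are pairwise distinct, because $\log10<\chi(\cf)<\log11$. For a finite non-empty set $\Gamma$ of expansions, let $\gamma$ be its fastest element and let $\Gamma'=\Gamma\setminus\{\gamma\}$. Write $T_\gamma=T_{\sigma(\Gamma)}^{\,o(\Gamma)}$, where $\sigma(\Gamma)$ is $\cf$ or a base that is not a perfect power, and $o(\Gamma)$ is a positive integer.

A \emph{grid box} is a box whose sides have their endpoints in $2^{-L}\mathbb Z$. It is \emph{dyadic} if each side has the form $[a2^{-p},(a+1)2^{-p})$ with $0\leq p\leq L$. In dimension $d-1$, every point lies in $(L+1)^{d-1}$ dyadic boxes, and every grid box is a disjoint union of at most $(2L)^{d-1}$ dyadic boxes. In dimension $0$ there is one point and one box.

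The algorithm defines nested cf-ary intervals $\Omega_s$ of orders $r_s$.

\begin{description}
\item[\textnormal{\em Initial step.}] Let $r_1=r_*$, and let $\Omega_1$ be the interval whose $r_1$ digits all equal $1$.

\item[\textnormal{\em Step $s\geq1$.}] Put $r=r_s$, and let $L,t,w,k$ be the corresponding parameters. Let $z$ be the midpoint of $\Omega_s$.

Index the coordinates of $\R^D$ by the triples $(l,\Gamma,B)$ such that $l\leq t$, $\emptyset\neq\Gamma\subset\{\cf,2,\dots,t\}$, and $B\subset[0,1)^{\Gamma'}$ is a dyadic box that contains $T_{\Gamma'}^nz$ for some $n$ with $1\leq n\leq r^2$. The entry of $u_{\sigma,i}$ at $(l,\Gamma,B)$ is
\[
c_\Gamma=\big(t\,2^t(L+1)^{\#\Gamma-1}\big)^{-1/2}
\]
if $\sigma=\sigma(\Gamma)$ and $i=o(\Gamma)n$ for some $n\in A_l$ with $T_{\Gamma'}^nz\in B$. Otherwise it is $0$.

For Theorem~\ref{thm:main}, let $V$ be the standard basis of $\R^D$. For Theorem~\ref{thm:dim}, let $V$ contain one vector for each $l$, each $\Gamma$ and each grid box in $[0,1)^{\Gamma'}$. This vector has the entry $(2L)^{-(\#\Gamma-1)/2}$ at the coordinates $(l,\Gamma,B)$ with $B$ in the dyadic decomposition of the grid box, and $0$ elsewhere.

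Apply Lemma~\ref{lem:main} to $I_0=\Omega_s$. Let $\Omega_{s+1}$ be a balanced interval, and let $r_{s+1}=r+k$.
\end{description}

The hypotheses of the lemma hold. There are at most $t2^t$ pairs $(l,\Gamma)$, so $|u_{\sigma,i}|\leq1$ and $D\leq t2^tr^2(L+1)^t\leq r^3$. For the second choice of $V$ we have $\#V\leq t2^t(2^L+1)^{2t}\leq r^{5t}$.

The intervals $\Omega_s$ have a single common point $x$. It is irrational, and its $n$th partial quotient is at most $n^2$.

\subsection{Correctness}

Put $\vartheta=3/2$ for the first choice of $V$ and $\vartheta=1$ for the second. We show that, whichever balanced intervals are chosen,
\begin{equation}\label{eq:goal}
\Delta_N^{\Gamma,A_l}(x)=O\big((\log N)^{12.5+\vartheta(d-1)}\big),\qquad d=\#\Gamma.
\end{equation}
This gives the discrepancy bounds of both theorems. In this subsection the implied constants may depend on $\Gamma$ and $l$.

Let $\sigma=\sigma(\Gamma)$, and let $i(s)$ be the least index with $\pos_{\Omega_s}(\sigma,i(s))\geq w_s$, where $w_s$ is the value of $w$ at step $s$. The sequence $i(s)$ is non-decreasing. We say that $n$ \emph{belongs to step $s$} if $i(s)\leq o(\Gamma)n<i(s+1)$. In that case
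\[
\pos_{\Omega_{s+1}}(\sigma,o(\Gamma)n)<w_{s+1}\leq2w_s.
\]
So $n\leq r_s^2$, and for large $s$ the inequality~\eqref{eq:balanced} of step $s$ covers the index $o(\Gamma)n$. Since $|\Omega_s|\leq2^{-r_s}$, we also have $r_s=O(n)$. Therefore the integers $n\leq N$ belong to $O(\log N\log\log N)$ steps. We may disregard a bounded number of initial steps.

Let $s$ be large, let $B\subset[0,1)^{\Gamma'}$ be a grid box of step $s$, and let $U$ be an interval. By~\eqref{eq:balanced} and the choice of the vectors,
\begin{equation}\label{eq:step}
\sum_{\substack{n\in A_l,\ n\leq N\\ n\text{ belongs to step }s}}\one_B(T_{\Gamma'}^nz)\big(\one_U(T_\gamma^nx)-\mu_\gamma(U)\big)=O\big(t^{10}2^{t/2}L^{11+\vartheta(d-1)}\big).
\end{equation}
Indeed, for the first choice of $V$ we divide~\eqref{eq:balanced} by $c_\Gamma$ and sum over at most $(2L)^{d-1}$ dyadic boxes. For the second choice we divide it by $c_\Gamma(2L)^{-(d-1)/2}$. As $2^{t/2}\leq L^{1/4}$, the sum of the bounds~\eqref{eq:step} over the steps is within the bound in~\eqref{eq:goal}.
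\smallskip

{\em One expansion.} If $d=1$, the factor $\one_B$ equals $1$. So~\eqref{eq:goal} is proved in this case.
\smallskip

{\em The length of $\Omega_s$.} Put $r=r_s$. Since $|T'(y)|=y^{-2}$,
\[
-\log|\Omega_s|=-2\sum_{n=0}^{r-1}\log T^nx+O(1).
\]
All the points in this sum are at least $1/(2r^2)$. The function $-2\log\max(y,1/(2r^2))$ has variation $O(\log r)$, and its $\mu$-integral is $\chi(\cf)+O(r^{-2})$. By integration by parts (Koksma's inequality) and the case $\Gamma=\{\cf\}$ of~\eqref{eq:goal},
\begin{equation}\label{eq:levy}
-\log|\Omega_s|=\chi(\cf)\,r_s+O\big((\log r_s)^{13.5}\big).
\end{equation}

{\em Several expansions.} Let $d\geq2$, and assume~\eqref{eq:goal} for smaller sets. Let $n$ belong to step $s$. By~\eqref{eq:levy}, and because $r_{s+1}/r_s\to1$,
\[
n\chi(\gamma)=(1+o(1))\,\chi(\cf)\,r_s.
\]
So there is $\epsilon>0$, depending only on $\Gamma$, such that $n\chi(\gamma')\leq(1-\epsilon)\chi(\cf)r_s$ for all $\gamma'\in\Gamma'$ and all large $s$. If $\gamma'$ is a base $b$, this makes $b^n|\Omega_s|$ exponentially small in $r_s$. If $\gamma'=\cf$, then $T^n\Omega_s$ is a cf-ary interval of order at least $\epsilon r_s$. In both cases, for large $s$, the points $T_{\gamma'}^nx$ and $T_{\gamma'}^nz$ are within $r_s^{-2}$ of each other modulo $1$.

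Now let $B\times U$ be any box, with $B\subset[0,1)^{\Gamma'}$. At step $s$, round $B$ to a grid box $B_s$ by moving each endpoint by at most $r_s^{-2}$. Suppose that $n$ belongs to step $s$ and $\one_B(T_{\Gamma'}^nx)\neq\one_{B_s}(T_{\Gamma'}^nz)$. Then some coordinate $T_{\gamma'}^nx$ is within $2r_s^{-2}\leq2/n$, modulo $1$, of an endpoint of the corresponding side of $B$. By the case $d=1$ with $A_1=\N$, this happens for $O((\log N)^{12.5})$ integers $n\leq N$ in each range $[2^p,2^{p+1})$. So it happens for $O((\log N)^{13.5})$ integers $n\leq N$ in all, uniformly in $B$. Summing~\eqref{eq:step} over the steps, we obtain
\[
\sum_{n\in A_l,\ n\leq N}\one_B(T_{\Gamma'}^nx)\big(\one_U(T_\gamma^nx)-\mu_\gamma(U)\big)=O\big((\log N)^{12.5+\vartheta(d-1)}\big).
\]
The counting error for $B\times U$ differs from this sum by at most $\Delta_N^{\Gamma',A_l}(x)$. This proves~\eqref{eq:goal}.

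\subsection{Computational complexity}\label{sec:complexity}

We first prove part~2 of Lemma~\ref{lem:main}. Say that a quantity \emph{can be approximated} if, for every fixed $\alpha$, it can be computed with error at most $r^{-\alpha}$ in a number of bit operations polynomial in $r$. Call a function on $[0,1]$ \emph{tame} if its supremum norm and its Lipschitz constant are $r^{O(1)}$ and its values can be approximated. The integral of a tame function can be approximated by a Riemann sum.
\smallskip

{\em Transfer operators.} If $g$ is tame and $n\leq r^2+1$, then $\cL_\sigma^ng$ is tame. To compute it, evaluate $\cL_\sigma g$ on a uniform grid of polynomial size, truncating the series if $\sigma=\cf$, interpolate linearly, and repeat. By Lemma~\ref{lem:GKL} the exact iterates have Lipschitz constants $r^{O(1)}$. The errors only add up, because neither $\cL_\sigma$ nor interpolation increases the supremum norm. Hence $g_i$ and $\cL_\sigma g_i$ are tame. So we can approximate the vectors of $\cN_\sigma$, the matrices
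\[
\Sigma_{\sigma,i}=G^{-2}\int\big(g_ig_i^\top-(\cL_\sigma g_i)(\cL_\sigma g_i)^\top\big)\,d\mu_\sigma,
\]
and the vectors $\nu_i$, which are obtained by applying contractions.
\smallskip

{\em Averages over a moderate interval $I$.} We claim that $E_IZ_j$ and $E_I[Z_{j'}Z_j^\top]$ can be approximated. For a base, $Z_j$ is an explicit combination of polynomially many functions $e(\xi x)$, where $\xi$ is an integer with polynomially many bits. For the continued fraction, it is a sum of two functions of the form $g\circ T^n$ with $g$ tame. So there are three kinds of average.
\begin{enumerate}
\item The average $E_Ie(\xi x)$ is given by an elementary formula with rational arguments.

\item Consider $E_I[g(T^nx)\tilde g(T^{n'}x)]$ with $g$ and $\tilde g$ tame. Substitute $x=\psi_I(y)$. A factor whose exponent is at most $\ord I$ becomes a tame function of $y$. So the average takes the form
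\[
\int\omega_0\cdot(\omega_1\circ T^p)\cdot(\omega_2\circ T^{p+p'})\,d\mu=\int\cL_\cf^{p'}\big(\omega_1\,\cL_\cf^p\omega_0\big)\,\omega_2\,d\mu,
\]
with $p,p'\geq0$ and tame $\omega_0,\omega_1,\omega_2$. The last integrand is tame.

\item Consider $E_I[g(T^nx)e(\xi x)]$. Let $p$ be a large constant multiple of $L$, the constant depending on the required precision. If $n\geq\ord I+p$, use Lemma~\ref{lem:mix}.1. Otherwise $g\circ T^n$ varies by at most $2^{-p}\Lip g$ on each cf-ary $J\subset I$ of order $\ord I+2p$. By~\eqref{eq:moment}, the intervals with $|J|<(2C_0)^{-8p}|I|$ have total length at most $4^{-p}|I|$, and we discard them. The others number $r^{O(1)}$, and a search through the tree of children lists them. On each we are left with an average of the first kind.
\end{enumerate}

{\em Choosing the children.} When $\#V\leq r^3$ there are polynomially many tests. The numbers $p_J$, $Y$ and $P$ are explicit expressions in the vectors $\theta_j$ and $S_\sigma$ and in the quantities above. So we can approximate $\Phi_J$ for each of the $r^2$ children $J$ with digit at most $r^2$. We choose one that minimises $\Phi_J$ up to an error of $r^{-10}$. These children have total probability at least $1-3/r^2$, so Lemma~\ref{lem:potential} gives
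\[
\Phi_J\leq(1-3/r^2)^{-1}\Phi+r^{-10}.
\]
After each operation we round $\theta_j$ and $S_\sigma$ to precision $r^{-\alpha}$ and regard the rounded values as the state. For a large constant $\alpha$, this multiplies $\Phi$ by at most $1+r^{-10}$, and it stays within the margin left in the proofs of Lemmas~\ref{lem:invariant} and~\ref{lem:success}. A run has $O(tr^2)$ operations, of which $k\leq r$ are refinements. Hence $\Phi\leq1/4+O(1/r)$ throughout, and the run does not fail. By Lemma~\ref{lem:success} it ends in a balanced interval. This proves part~2 of Lemma~\ref{lem:main}.
\smallskip

{\em Total cost.} At step $s$ the midpoint $z$ is a rational with $O(r\log r)$ bits. The points $T_{\Gamma'}^nz$ and the list of coordinates $(l,\Gamma,B)$ are computed exactly in time polynomial in $r$. For Theorem~\ref{thm:main} we have $\#V=D\leq r^3$, so the whole step takes time polynomial in $r_s$. The first $n$ partial quotients are determined by the steps with $r_s<n$, and there are fewer than $n$ of these. Together with~\eqref{eq:goal}, this proves Theorem~\ref{thm:main}.\qed

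\subsection{Hausdorff dimension}

Take the second choice of $V$ and allow every balanced interval at every step. All the resulting numbers satisfy~\eqref{eq:goal} with $\vartheta=1$, so it remains to show that they form a set of dimension $1$.

Define a probability measure on this set by dividing the mass of each possible $\Omega_s$ among its balanced subintervals, in proportion to their lengths. By part~1 of Lemma~\ref{lem:main}, the mass of each possible $\Omega_s$ is at most
\[
\frac{|\Omega_s|}{|\Omega_1|}\prod_{s'<s}2\exp\Big(\frac{r_{s'+1}-r_{s'}}{w_{s'}}\Big)=e^{o(r_s)}|\Omega_s|,
\]
because $s=o(r_s)$ and $w_s\to\infty$. Given a short interval $U$, choose $s$ with $2^{-r_s}\leq|U|<2^{-r_{s-1}}$. The possible intervals $\Omega_s$ are disjoint and have length at most $2^{-r_s}$. So those that meet $U$ have total length at most $3|U|$. Since $r_s\leq2r_{s-1}$, the mass of $U$ is at most $3e^{o(r_s)}|U|=|U|^{1-o(1)}$. By the mass distribution principle the set has Hausdorff dimension $1$. This proves Theorem~\ref{thm:dim}.\qed

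\end{document}
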